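# A square-root law for parametric cuts, matchings and matroid intersection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the number of optimal solutions that occur when the weights of a combinatorial problem depend affinely on $d$ parameters. For minimum cut with $m$ arcs, the worst case is $2^{\Theta(\sqrt{dm})}$ for all $d\le m/\log^2m$. This answers a question of Allman, Lo and McCormick. For perfect matching in an arbitrary $n$-vertex graph we prove the upper bound $2^{O(\sqrt{dn}\log^2n)}$, and we prove a similar bound for matroid intersection. In particular, every planar shadow of the Birkhoff polytope has $2^{O(\sqrt n\log^2n)}$ vertices, where the previous bound was $2^{O(n)}$. All bounds hold for arbitrary real coefficients.

## 1. Introduction

Let $\mathcal F$ be a family of subsets of a finite set $E$, and let $w:\mathbb R^d\to\mathbb R^E$ be affine. The **parametric complexity** of $(\mathcal F,w)$ is the least size of a subfamily that contains a minimum-$w(\lambda)$-weight member of $\mathcal F$ for every $\lambda$. For cuts, we consider only those $\lambda$ with $w(\lambda)\ge0$.

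This quantity bounds the number of linear pieces, or cells, of the optimal value function. Taking $w(\lambda)=\pi^{\mathsf T}\lambda$, it also bounds the number of vertices of the *shadow* $\pi(\operatorname{conv}\mathcal F)$, for any linear map $\pi:\mathbb R^E\to\mathbb R^d$. See [14] for a survey. Throughout, $\log$ is to base 2 and implied constants are absolute.

### Previous results

For shortest paths with one parameter, the worst case is $n^{\Theta(\log n)}$, by results of Gusfield and Carstensen (see [7, 13]).

**Cuts.** Carstensen [3] and Mulmuley [12] constructed one-parameter networks with $n$ nodes and $2^{\Omega(n)}$ cells. Source-sink monotone networks with one parameter have only $O(n)$ cells [8]. Allman, Lo and McCormick [1] showed that with two monotone parameters, all $2^n$ cuts can occur.

These constructions are dense, and [1] asks whether sparser networks have fewer cells. For general sparse networks, I know of no earlier bound better than $2^{O(n)}$.

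**Matchings.** Perfect matching inherits the lower bound $n^{\Omega(\log n)}$ from shortest paths. For planar shadows of the Birkhoff polytope, the convex hull of the $n\times n$ permutation matrices, Hrubeš and Yehudayoff [9] give the upper bound $2^{O(n)}$ and pose the true growth rate as an open problem. To my knowledge, no subexponential upper bound was known, even for bipartite graphs and one parameter.

### New results

**Theorem 1.** Minimum $s$–$t$ cut in a directed network with at most $m\ge2$ arcs and $d$ parameters has parametric complexity at most
$$2^{O(\sqrt{dm}+d\log m)}.$$
For $1\le d\le m/\log^2m$, the worst case is $2^{\Theta(\sqrt{dm})}$. For $d\ge2$ in this range, it is attained by source-sink monotone networks.

Thus, for fixed $d$, exponentially many cells in the number of nodes require a quadratic number of arcs.

**Theorem 2.** Let $|E|=m$ and $r\ge2$. Let $\mathcal F$ be either

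- **(I)** the common bases of two matroids of rank $r$ on $E$, or
- **(II)** the perfect matchings of a graph with $2r$ vertices and edge set $E$, not necessarily bipartite.

With $d$ parameters, the parametric complexity is at most $m^{O(\sqrt{dr}\,\log r)}$.

**Corollary 3.**

1. Every $d$-dimensional shadow of the perfect matching polytope of a simple $n$-vertex graph has at most $2^{O(\sqrt{dn}\log^2n)}$ vertices. The same holds for the Birkhoff polytope.
2. One-parameter minimum-weight perfect matching can be solved for all $\lambda$ with $2^{O(\sqrt n\log^2n)}$ ordinary matching computations.
3. Minimum-cost flow with $d$-parameter costs, fixed integer demands, and fixed integer capacities of total $U\ge 2$ has parametric complexity $2^{O(\sqrt{dU}\log^2U)}$.

*Proof.* Part 1 follows from $m\le n^2$. Part 2 follows from the Eisner–Severance method [4], which uses a constant number of optimizations per linear piece.

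For part 3, split the arcs into $U$ unit arcs. Give each unit arc $uv$ two elements: "used", placed at $v$, and "unused", placed at $u$ with cost zero. An integral flow chooses one element per unit arc and a prescribed number of elements at each node. These choices are the common bases of two partition matroids of rank $U$. ∎

The $\tau$-conjecture for Newton polygons [10], combined with depth reduction for the determinant, would bound planar shadows of the Birkhoff polytope by $2^{O(\sqrt n\log n)}$. Corollary 3 proves this consequence unconditionally, up to one logarithmic factor in the exponent. I do not determine the true growth rate for matchings: the lower bound remains $n^{\Omega(\log n)}$.

### Method and credit

We encode an optimal solution in two parts. The first is the position of $\lambda$ in a hyperplane arrangement that compares short signed sums of weights. The second is the restriction of the solution to a small set of "pinned" elements. The main task is to find one small set that works at all scales of the weights at once.

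Several ingredients have precedents:

- Comparing weight vectors by their signs on small integer vectors is an idea of Frank and Tardos [6].
- Section 3 uses a thresholded form of the Picard–Queyranne description of minimum cuts [15].
- Section 4 uses ball growing [11], with separators charged to the smaller side as in decremental graph decompositions [2].
- Short cycles, and alternating walks that respect tight odd cuts, are central to the isolation results [5, 18].

## 2. Certificates

Fix a finite set $Z=-Z\subseteq\mathbb Z^E$ and a positive integer $R$. Define the set of *tests*
$$T=\{R^2z-pz' : z,z'\in Z,\ p\in\mathbb Z,\ |p|\le R^2\}.$$
Then $|T|\le(2R^2+1)|Z|^2$. Write $w\sim w'$ if $w\cdot\tau$ and $w'\cdot\tau$ have the same sign in $\{-,0,+\}$ for every $\tau\in T$.

A vector $c$ with $w\cdot c>0$ is **certified at $w$** if
$$c=z_1+\dots+z_q,\qquad q\le R,\quad z_i\in Z,\quad |w\cdot z_i|\le R\,(w\cdot c).$$

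**Lemma 4.** If $c$ is certified at $w$ and $w'\sim w$, then $w'\cdot c>0$.

*Proof.* Choose $z^*\in\{\pm z_1,\dots,\pm z_q\}$ maximizing $\mu=w\cdot z^*$. Then $0<\mu\le R\,(w\cdot c)$. The test $R^2z^*$ gives $w'\cdot z^*>0$.

Put $p_i=\lfloor R^2(w\cdot z_i)/\mu\rfloor$, so $|p_i|\le R^2$. The test $R^2z_i-p_iz^*$ is nonnegative on $w$, hence on $w'$. Summing over $i$ gives
$$R^2\,(w'\cdot c)\ge\Big(\sum_ip_i\Big)(w'\cdot z^*).$$
Finally, $\sum_ip_i>R^2(w\cdot c)/\mu-q\ge R-q\ge0$. ∎

**Lemma 5.** Suppose that within each $\sim$-class, at most $M$ members of $\mathcal F$ occur as a unique optimum. For cuts, count only nonnegative weight vectors. Then the parametric complexity is at most $M(2|T|+1)^d$.

*Proof.* Choose $g\in\mathbb R_{>0}^E$ with distinct subset sums. For each $\lambda$, select the $w(\lambda)$-optimum of least $g$-weight. Only finitely many solutions are selected. Fix one witnessing $\lambda$ for each.

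For a sufficiently small common $\varepsilon>0$, each selected solution is the unique optimum of $w(\lambda)+\varepsilon g$ at its witness. The class of this vector is determined by the signs of $|T|$ affine functions of $\lambda$. By the standard bound on the number of faces of a hyperplane arrangement, there are at most $(2|T|+1)^d$ sign vectors. ∎

## 3. Minimum cuts: proof of Theorem 1

We may assume that there are no isolated nodes, so there are at most $2m$ nodes. A *cut* is a node set $Y$ containing $s$ but not $t$. Let $\delta^+(Y)$ be the set of arcs leaving $Y$. These arc sets form $\mathcal F$.

The *volume* of a node set is the sum of its in-degrees and out-degrees. Fix a positive integer $\ell$, and call a node set *heavy* if its volume exceeds $\ell$.

Put $R=2m$. Let $Z$ consist of all $\{0,\pm1\}$-vectors supported on the arcs touching some node set $J$ that is not heavy and is connected in the underlying undirected graph.

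There are at most $2m\cdot2^\ell$ such sets $J$. Indeed, choose a starting node of $J$ and explore the arc ends at discovered nodes in a fixed order. For each arc end, record whether the opposite end lies in $J$. This uses at most $\ell$ bits. Hence
$$|Z|\le2m\cdot6^\ell,\qquad |T|\le m^{O(1)}36^\ell.\tag{1}$$

### Pinning a cut

Let $w\ge0$ have the unique optimum $X=\delta^+(A)$, and fix a maximum flow $x$. Each arc $e=uv$ gives a residual arc $uv$ of capacity $w_e-x_e$ and a residual arc $vu$ of capacity $x_e$. For every cut $Y$,
$$w(\delta^+(Y))-w(X)=\text{total residual capacity leaving }Y.\tag{2}$$

For $\theta>0$, let $D_\theta$ be the digraph of residual arcs of capacity greater than $\theta$. A *cluster* is a strong component of some $D_\theta$.

The digraphs $D_\theta$ are nested, so any two clusters are nested or disjoint. The inclusion-minimal heavy clusters are therefore disjoint, and there are at most $\kappa=2m/\ell$ of them.

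**Lemma 6.** Let $S$ be a node set meeting every minimal heavy cluster. Let $Y$ be a cut with $Y\cap S=A\cap S$ and $\delta^+(Y)\ne X$. Then $c=\mathbf1_{\delta^+(Y)}-\mathbf1_X$ is certified at $w$.

*Proof.* Put $\theta=w\cdot c>0$. Call a cut *closed* if no arc of $D_\theta$ leaves it. By (2), $A$ and $Y$ are closed, and hence so is $A\cap Y$. Also by (2), every closed cut has weight between $w(X)$ and $w(X)+m\theta$.

Closed cuts are unions of strong components of $D_\theta$. We can pass from a closed cut to any larger one, through closed cuts, by adding components one at a time in reverse topological order. Going through $A\cap Y$, we obtain closed cuts
$$A=Y_0,Y_1,\dots,Y_q=Y,\qquad q\le2m,$$
in which consecutive cuts differ by a cluster contained in $A\triangle Y$.

Each of these clusters is connected. It misses $S$, so it is not heavy. Thus $z_i=\mathbf1_{\delta^+(Y_i)}-\mathbf1_{\delta^+(Y_{i-1})}$ belongs to $Z$. Moreover, $|w\cdot z_i|\le m\theta$ and $\sum_i z_i=c$. ∎

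### Counting

Fix a $\sim$-class and a vector $w'$ in it. For each unique optimum $X$ occurring in the class, fix $w$, $A$ and $x$ as above.

For any $S$ as in Lemma 6, the pair $(S,A\cap S)$ determines $X$. Indeed, by Lemmas 4 and 6, $X$ is the unique $w'$-minimum arc set among the cuts that agree with $A$ on $S$.

To describe this pair cheaply, draw independent nodes $v_1,v_2,\dots$, each with probability proportional to its degree. For every minimal heavy cluster associated with $X$, take the first index $i$ such that $v_i$ lies in it. Let $I(X)$ be the set of these indices.

There are at most $\kappa$ indices, each of expectation at most $\kappa$. By Markov's inequality and averaging, some fixed sequence satisfies
$$\sum_{i\in I(X)}i\le2\kappa^2$$
for at least half of the optima $X$ in the class.

Each such $X$ is determined by $I(X)$ and one bit per index, recording whether $v_i\in A$. Give a set $I$ the weight $\exp(-\sum_{i\in I}i/\kappa)$. Each description under consideration has weight at least $e^{-2\kappa}$, so their number is at most
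$$e^{2\kappa}\prod_{i\ge1}(1+2e^{-i/\kappa})\le e^{4\kappa}.$$
The class therefore has at most $2e^{4\kappa}$ unique optima.

Lemma 5 and (1) give the bound $2^{O(d\ell+d\log m+m/\ell)}$. Taking $\ell=\lceil\sqrt{m/d}\rceil$ proves the upper bound. If $d\le m/\log^2m$, then $d\log m\le\sqrt{dm}$.

### The lower bound

The main construction of [1] is a two-parameter source-sink monotone network with $k$ internal nodes and at most $2k^2$ arcs, in which each of the $2^k$ cuts is the unique minimum for some parameter value.

For $d\ge2$, put $k=\lfloor\sqrt{m/d}\rfloor$. Take $\lfloor d/2\rfloor$ copies that share only $s$ and $t$, each with its own two parameters. The resulting network has at most $m$ arcs and $2^{k\lfloor d/2\rfloor}=2^{\Omega(\sqrt{dm})}$ cells.

For $d=1$, use the networks of [12], which have $k$ nodes, nonnegative capacities on a parameter interval, and $2^{\Omega(k)}$ cells in that interval. Take $k=\Theta(\sqrt m)$. ∎

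## 4. Matchings and matroid intersection

Let $\mathcal F$ be as in Theorem 2. Fix an integer $1\le h\le r$, and now apply Section 2 with
$$\Delta=54h\lceil\log r\rceil,\qquad \ell=8\Delta,\qquad R=2r\ell,\qquad Z=\{z\in\mathbb Z^E:\|z\|_1\le\ell\}.$$
Since $|Z|\le(2m+1)^\ell$, we have $|T|=m^{O(h\log r)}$.

**Theorem 7 (pinning).** Let $X$ be the unique $w$-optimum in $\mathcal F$. There is a set $S\subseteq X$ with $|S|\le(r\log r)/h$ such that, for every $w'\sim w$, the set $X$ is the unique $w'$-optimum among the members of $\mathcal F$ containing $S$.

*Proof of Theorem 2 from Theorem 7.* Within a class, $S$ determines $X$. So Lemma 5 applies with $M=(m+1)^{(r\log r)/h}$ and gives the bound
$$m^{O((dh+r/h)\log r)}.$$
For $d\le r$, take $h=\lceil\sqrt{r/d}\rceil$. For $d>r$, use $|\mathcal F|\le m^r$. ∎

It remains to prove Theorem 7. Fix $w$ and $X$. From now on, "certified" means certified at $w$.

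### 4.1 Moves

In case (I), the *exchange digraph* has node set $E$. For $x\in X$ and $y\notin X$, it has an arc $x\to y$ if $X-x+y$ is a base of the first matroid. It has an arc $y\to x$ if $X-x+y$ is a base of the second. A **move** is the signed incidence vector of the nodes of a simple directed cycle, with $-1$ on elements of $X$ and $+1$ on the others.

In case (II), a **move** is the signed incidence vector of the edges of an $X$-alternating cycle, with the same sign convention.

The **trace** of a move $c$ is $\operatorname{tr}(c)=\{e:c_e=-1\}\subseteq X$. Thus $\|c\|_1=2|\operatorname{tr}(c)|$. We need two properties.

- **(M1)** Every move $c$ has $w\cdot c>0$.
- **(M2)** For every $Y\in\mathcal F$ other than $X$, the vector $\mathbf1_Y-\mathbf1_X$ is a nonempty sum of moves with traces in $X\setminus Y$.

For matchings, both are immediate.

For matroids, we use two standard facts [17, Chapters 39 and 41]. First, the exchange digraph of a minimum-weight common base has no negative-weight cycle. Since $X$ remains optimal for $w-\varepsilon c$ when $\varepsilon>0$ is small, this gives (M1).

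Second, for bases $X,Y$ of a matroid, there is a bijection $\beta:X\setminus Y\to Y\setminus X$ such that each $X-x+\beta(x)$ is a base. Applying this to both matroids partitions $X\triangle Y$ into directed cycles, which gives (M2).

Every move with $|\operatorname{tr}(c)|\le2h$ belongs to $Z$, and so is certified.

### 4.2 Recursive splitting

For $K\subseteq X$, let $\mathcal U(K)$ be the set of uncertified moves whose traces lie in $K$.

A **split** of $K$ consists of a partition of $K$ into nonempty sets $K_1,K_2$ and a set $S\subseteq X$ such that:

- $h|S|\le\min(|K_1|,|K_2|)$;
- if the trace of a move in $\mathcal U(K)$ meets both $K_1$ and $K_2$, then it meets $S$.

**Proposition 8.** If $\mathcal U(K)$ is nonempty, then $K$ has a split.

*Proof of Theorem 7 from Proposition 8.* We show by induction on $k=|K|\ge1$ that at most $(k\log k)/h$ elements of $X$ suffice to meet all traces of moves in $\mathcal U(K)$.

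If $\mathcal U(K)$ is empty, there is nothing to prove. Otherwise take a split, with part sizes $k_1\le k_2$. Combine its set $S$ with the sets supplied by induction for $K_1$ and $K_2$. The union meets every required trace. Since $2k_1\le k$, its size is at most
$$\frac{k_1+k_1\log k_1+k_2\log k_2}{h}\le\frac{k\log k}{h}.$$

Let $S$ be the set obtained for $K=X$. Suppose that $Y\ne X$ is a member of $\mathcal F$ containing $S$. The moves in (M2) have traces disjoint from $S$, so they are certified. Lemma 4 gives $w'(Y)>w'(X)$. ∎

### 4.3 Why a split exists

We will show that, without a split, the heaviest move in $\mathcal U(K)$ is certified. The next lemma contains everything specific to the two problems. It is proved in Section 5.

We use digraphs, with loops and parallel arcs allowed, in which each node $v$ has a size $\sigma(v)$ and each arc $a$ has a label $z(a)\in\mathbb Z^E$. For a node set $U$, let $\sigma(U)$ be its total size, and let $\partial U$ be its set of out-neighbours outside $U$. For a walk $W$, let $z(W)$ be the sum of its labels. For a closed walk, let $\sigma(W)$ be the sum of the sizes of the tails of its arcs, with multiplicity.

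**Lemma 9.** Suppose that $\mathcal U(K)$ is nonempty and $K$ has no split. Put $k=|K|$ and $\theta=\max_{c\in\mathcal U(K)}w\cdot c$. Then there is a labelled digraph $D$, with integer node sizes in $[1,3h]$ of total at most $2k$, such that:

- **(a)** Every $c\in\mathcal U(K)$ equals $z(W)$ for a closed walk $W$ with at most $r$ arcs.
- **(b)** Every closed walk $W$ satisfies $\|z(W)\|_1\le4\sigma(W)$ and $|w\cdot z(W)|\le8r\theta\,\sigma(W)$.
- **(c)** Every node set $U$ satisfies $\operatorname{dist}(\sigma(U),k\mathbb Z)\le3h|\partial U|$.

Property (c) forces short paths.

**Lemma 10.** If $v$ is reachable from $u$ in $D$, then some directed $u$–$v$ path has total node size at most $\Delta$.

*Proof.* Put $H=3h$. Let $\rho(x)$ be the least total node size of a path from $u$ to $x$, counting both ends. Put $B_j=\{x:\rho(x)\le j\}$.

If $x\in\partial B_i$, then $i<\rho(x)\le i+\sigma(x)$. Hence $x$ lies in $\partial B_i$ for at most $\sigma(x)$ integers $i$, and
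$$\sum_{i=j}^{j+H-1}|\partial B_i|\le\sigma(B_{j+2H})-\sigma(B_j).\tag{3}$$

Let $I_j$ be the real interval $[\sigma(B_j),\sigma(B_{j+2H})]$, and let $b_j$ be its length. By (3), some $i\in[j,j+H)$ has $H|\partial B_i|\le b_j$. By (c), the point $\sigma(B_i)\in I_j$ is within $b_j$ of $k\mathbb Z$. So every point of $I_j$ is within $2b_j$ of $k\mathbb Z$.

If $H\le j<\rho(v)$, then $B_j$ contains $u$ but not $v$. Thus $\partial B_j$ is nonempty, and (3) gives $b_j\ge1$. Consequently
$$\int_{I_j}\frac{d\xi}{1+\operatorname{dist}(\xi,k\mathbb Z)}\ge\frac{b_j}{1+2b_j}\ge\frac13.$$

The intervals $I_H,I_{3H},I_{5H},\dots$ have disjoint interiors and lie in $[0,2k]$. The integral over $[0,2k]$ is $4\ln(1+k/2)\le4\ln r$. Therefore at most $12\ln r$ of the numbers $H,3H,5H,\dots$ are smaller than $\rho(v)$. It follows that
$$\rho(v)\le H(1+24\ln r)\le\Delta.\qquad∎$$

*Proof of Proposition 8.* Suppose that $K$ has no split, and take $D$ from Lemma 9. Choose $c\in\mathcal U(K)$ with $w\cdot c=\theta$. By (a), $c$ is the label sum of a closed walk with arcs $a_i:v_i\to v_{i+1}$, where $1\le i\le q\le r$ and $v_{q+1}=v_1$.

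By Lemma 10, there are paths $P_i$ from $v_1$ to $v_i$ and $Q_i$ from $v_i$ to $v_1$, each of total node size at most $\Delta$. Put $Q_{q+1}=Q_1$. Telescoping gives
$$c=\sum_{i=1}^q\big(z(P_i\,a_i\,Q_{i+1})-z(P_i\,Q_i)\big).$$

There are $2q\le R$ closed walks on the right, each of size at most $2\Delta$. By (b), each of their label sums has $\ell_1$-norm at most $8\Delta=\ell$, and its weight has absolute value at most $16r\Delta\theta=R\theta$. So $c$ is certified, a contradiction. ∎

## 5. Proof of Lemma 9

### 5.1 Matroid intersection

The nodes of $D$ are the elements of $K$, each of size 1. For every $c\in\mathcal U(K)$, choose an exchange cycle
$$x_1\to y_1\to x_2\to\dots\to y_q\to x_1$$
with vector $c$. Add arcs $x_i\to x_{i+1}$ labelled $\mathbf1_{y_i}-\mathbf1_{x_i}$, with indices modulo $q$. This gives (a) and the norm bound in (b).

A closed walk in $D$ corresponds to a closed walk in the exchange digraph. Its label sum is a sum of moves, and so has nonnegative weight. Hence there is a potential $\varphi$ on the nodes such that every arc $a:u\to v$ has nonnegative reduced weight
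$$w\cdot z(a)+\varphi(u)-\varphi(v).$$
Each arc lies on a closed walk of weight at most $\theta$, so its reduced weight is at most $\theta$. Therefore $0\le w\cdot z(W)\le\theta\,\sigma(W)$ for every closed walk $W$. This proves (b).

Let $U$ be a nonempty proper subset of $K$. If the trace of a move in $\mathcal U(K)$ meets both $U$ and $K\setminus U$, then it meets $\partial U$. Since there is no split,
$$h|\partial U|>\min(|U|,k-|U|).$$
This proves (c), which is trivial for $U=\varnothing$ and $U=K$.

### 5.2 Perfect matchings

Let $V$ be the vertex set, and let $\delta(B)$ be the set of edges with exactly one end in $B\subseteq V$. In a nonbipartite graph, splicing cheap alternating cycles may produce an expensive walk, because of the odd-cut constraints. We construct $D$ so that splicing occurs only at safe edges.

**Step 1: rigid cuts.** We use Edmonds' perfect matching polytope theorem, in the form that provides a laminar optimal dual solution [17, Chapters 25–26]. There are a laminar family $\mathcal L$ of odd vertex sets, containing all singletons, and real numbers $y_B$ for $B\in\mathcal L$, such that:

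- $y_B\ge0$ whenever $|B|>1$;
- the reduced weights $\bar w_e=w_e-\sum_{B:\,e\in\delta(B)}y_B$ are nonnegative and vanish on $X$;
- for each $B\in\mathcal L$, exactly one edge $e_B$ of $X$ lies in $\delta(B)$.

By laminarity, $\mathcal L$ has at most $2r-1$ nonsingleton members. For every vector $z$,
$$w\cdot z=\bar w\cdot z+\sum_{B\in\mathcal L}y_B\,z(\delta(B)),\tag{4}$$
where $z(F)=\sum_{e\in F}z_e$.

Let $c\in\mathcal U(K)$ have alternating cycle $C$. Then
$$c(\delta(B))=|(X\triangle C)\cap\delta(B)|-1$$
is a nonnegative integer, and is zero for singletons. Also $\bar w\cdot c=\sum_{e\in C}\bar w_e$. So all terms in (4) are nonnegative, and their sum is at most $\theta$.

Call $B\in\mathcal L$, and its cut $\delta(B)$, **rigid** if $B$ is a singleton or $y_B>\theta$. We have shown that
$$0\le\bar w_e\le\theta\ \text{ for } e\in C,\qquad c(\delta(B))=0\ \text{ for rigid }B.\tag{5}$$
In particular, $C$ uses either no edge of a rigid cut, or exactly two edges, one of which is $e_B$.

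**Step 2: blocks.** Uncertified moves have more than $2h$ elements in their traces, so $k>2h$. For $A\subseteq V$, let $K[A]$ be the set of edges of $K$ with both ends in $A$. Call $A$ *light* if $|K[A]|\le h-1$.

Every rigid cut $\delta(B)$ has a light side. Otherwise, by (5), the parts $K[B]$ and $K\setminus K[B]$ together with $S=\{e_B\}$ would be a split. Choose a light side for each rigid $B$, choosing $B$ itself when it is a singleton.

Two chosen sides $A,A'$ cannot cover $V$. If they did, each edge of $K$ would lie inside $A$, lie inside $A'$, or be the unique edge of $X\cap\delta(A)$. This would give $k\le2h-1$.

Since $\mathcal L$ is laminar, one of the four sets
$$A\cap A',\qquad A\setminus A',\qquad A'\setminus A,\qquad V\setminus(A\cup A')$$
is empty. We have excluded the last possibility, so the chosen sides form a laminar family.

Call its maximal members **blocks**. They partition $V$. Each block is light and has a rigid cut. Every rigid cut equals $\delta(A)$ for a subset $A$ of some block.

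Exactly one edge of $X$ leaves each block. Call these edges **junctions**. They pair up the blocks. If a junction joins blocks $P$ and $P'$, call $K[P\cup P']$ its **group**. The nonempty groups partition $K$, and each has at most $2h-1$ elements.

**Step 3: the digraph.** For each junction with a nonempty group, give $D$ two nodes, one for each orientation of the junction. Each has size equal to the size of the group. The total size is $2k$.

Let $c\in\mathcal U(K)$ have cycle $C$. Its trace is too large for $C$ to lie in one block. By (5), $C$ passes exactly once through each block that it meets, using the block's junction and one nonmatching edge of the block's cut.

Consequently, $\operatorname{tr}(c)$ is contained in the union of the groups of the junctions on $C$. These junctions belong to $K$, so their groups are nonempty.

For each of the two directions around $C$, list its oriented junctions in order as $f_1,\dots,f_q$. Add an arc $f_i\to f_{i+1}$ for each $i$ modulo $q$. Label it by the restriction of $c$ to the stretch of $C$ from $f_i$, included, to $f_{i+1}$, excluded. This proves (a).

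Such a stretch consists of:

1. the junction $f_i$;
2. a path inside the block that $f_i$ enters;
3. one nonmatching edge between blocks;
4. a path inside the block that $f_{i+1}$ leaves.

Half of its edges are matching edges, and these lie in the groups of $f_i$ and $f_{i+1}$. Its label therefore has norm at most $2(\sigma(f_i)+\sigma(f_{i+1}))$. Summing around a closed walk gives $\|z(W)\|_1\le4\sigma(W)$.

**Step 4: closed walks have small weight.** We claim that $z(W)$ sums to zero on every rigid cut, for every closed walk $W$.

Write the cut as $\delta(A)$, where $A$ lies in a block $P$ with junction $f$. If the group of $f$ is empty, none of our cycles meets $P$, and the claim is trivial. Otherwise, let $f_{\rm in}$ and $f_{\rm out}$ be the orientations of $f$ into and out of $P$. Put $\eta=1$ if $f\in\delta(A)$, and $\eta=0$ otherwise.

Suppose that the cycle of $c\in\mathcal U(K)$ meets $P$. Then $c_f=-1$, so (5) gives
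$$c(\delta(A)\setminus\{f\})=\eta.$$
In either direction of traversal, all edges of this cycle that touch $P$, other than $f$, lie in one stretch. It is the stretch whose arc has tail $f_{\rm in}$ or head $f_{\rm out}$.

Using brackets for indicators, every arc $a:u\to v$ of $D$ therefore satisfies
$$z(a)(\delta(A)\setminus\{f\})=\eta\big([u=f_{\rm in}]+[v=f_{\rm out}]\big).$$
The $f$-coordinate of $z(a)$ is $-[u=f_{\rm in}]-[u=f_{\rm out}]$. Hence
$$z(a)(\delta(A))=\eta\big([v=f_{\rm out}]-[u=f_{\rm out}]\big).$$
This telescopes around a closed walk, proving the claim.

Now apply (4) to $z(W)$. The rigid terms vanish. Every edge in the support has $0\le\bar w_e\le\theta$, by (5). There are at most $2r-1$ remaining sets $B$, each with $0\le y_B\le\theta$. Therefore
$$|w\cdot z(W)|\le2r\theta\,\|z(W)\|_1\le8r\theta\,\sigma(W),$$
which completes (b).

**Step 5: expansion.** Let $U$ be a set of nodes of $D$. For $j\in\{0,1,2\}$, let $K^{(j)}$ be the union of the groups whose junction has exactly $j$ orientations in $U$. Let $S$ be the set of junctions with an orientation in $\partial U$. Then $|S|\le|\partial U|$.

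Suppose that the trace of $c\in\mathcal U(K)$ misses $S$. Each of the two closed walks constructed from $c$ avoids $\partial U$, so it lies wholly inside $U$ or wholly outside $U$. All junctions on the cycle therefore have the same number of orientations in $U$. Thus $\operatorname{tr}(c)$ lies in a single set $K^{(j)}$.

Let $K^{(i)}$ be a largest of the three sets. For $j\ne i$, we have $|K^{(j)}|\le k/2$. Since $K^{(j)}$, $K\setminus K^{(j)}$ and $S$ do not form a split, we get $|K^{(j)}|\le h|S|$.

Finally, $\sigma(U)=\sum_j j\,|K^{(j)}|$. Hence
$$|\sigma(U)-ik|\le\sum_{j\ne i}|j-i|\,|K^{(j)}|\le3h|S|\le3h|\partial U|.$$
This proves (c). The proofs of Lemma 9, Theorem 7 and Theorem 2 are complete. ∎

## 6. Two remarks

**Polynomial weights.** Affine dependence on $\lambda$ was used only to count sign vectors in Lemma 5. A family of $N$ polynomials of degree at most $b$ in $d$ variables has $(O(Nb))^d$ sign vectors [16]. The upper bounds in Theorems 1 and 2 therefore hold for polynomial weights of degree at most $b$, with an extra factor $b^d$.

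**The limit of the method.** The trade-off in Theorem 7 is optimal up to logarithmic factors. Take $\lfloor r/(\ell+1)\rfloor$ disjoint cycles of length $2\ell+2$, together with isolated edges. Choose $w$ generically, subject to the two perfect matchings of each cycle having equal weight.

Every test has support at most $2\ell$, so no nonzero test vanishes at $w$. A whole neighbourhood of $w$ thus lies in one class, and this class has $2^{\lfloor r/(\ell+1)\rfloor}$ unique optima. An exponent substantially below $\sqrt n$ for matchings would have to use the parametrization in some further way than counting these classes.
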